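\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Bridge number and meridional rank of highly twisted links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a combinatorial formula for the bridge number of every link with a sufficiently twisted prime diagram, and we show that the same formula gives its meridional rank. The twist regions may have any arrangement and any signs. The number of crossings required in each of them is linear in the bridge number, and this order of growth is optimal. The lower bound is proved by folding square complexes. The upper bound comes from a theorem of Seb\H{o} on graphs with edges of negative length.
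\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a link in $S^3$. Its meridional rank $\mu(L)$ is the size of a smallest generating set of $\pi_1(S^3\setminus L)$ consisting of meridians. The maxima of a bridge position supply such a set, so $\mu(L)$ is at most the bridge number $\beta(L)$. According to the meridional rank conjecture of Cappell and Shaneson~\cite[Problem 1.11]{Ki}, the two numbers always agree.

The known cases include links with $\mu=2$~\cite{BZm}, Montesinos links~\cite{BZ}, torus links~\cite{RZ}, graph knots~\cite{BDJW} and iterated Whitehead doubles of two-bridge knots~\cite{GGLW}. Baader, Blair and Kjuchukova~\cite{BBK} used Coxeter quotients to compute both invariants for twisted links, whose twist regions are all bands of a single checkerboard surface, and for a class of arborescent links. Their method was later applied to further arborescent links~\cite{BBKM} and to certain plats satisfying divisibility conditions~\cite{BKP1}. The bridge number is also known for tall, highly twisted plats~\cite{JM}.

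Each of these diagrammatic results prescribes how the twist regions are arranged. We compute both invariants for every arrangement, provided that the twist regions are long.

A \emph{pattern} $P=(\Gamma,M)$ is a connected trivalent graph $\Gamma\subset S^2$ with a perfect matching $M$. The edges outside $M$ are called \emph{strands}. A link has pattern $P$ if it is obtained by replacing each $v\in M$ with two arcs that run along $v$ and twist around each other, in either sense. We write $m_v$ for the number of crossings in this twist region. The pattern is \emph{reduced} if $\Gamma$ is simple and $3$-connected. Every prime, twist-reduced diagram with at least two twist regions has a reduced pattern; see~\cite{Pu}.

By a cycle we always mean an embedded circle. A cycle $Z\subset\Gamma$ \emph{turns} at a vertex if both of its edges there are strands. Let $t(Z)$ be the number of its turns.

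\begin{definition}
A \emph{bending} of $P$ is a function $w$ from the strands to $\mathbb Z$ such that
$$t(Z)+\sum_{e\subset Z}w(e)\in\{2,4,6,\dots\}\quad\text{for every cycle } Z\subset\Gamma.$$
The \emph{bending number} $\kappa(P)$ is the minimum of $\frac12\sum_e w(e)$ over all bendings.
\end{definition}

Think of the twist regions as vertical, and of $w(e)$ as the number of critical points on $e$. The condition then says that every cycle has as many maxima as minima, and at least one of each. However, $w$ is allowed to be negative. We will see that $\kappa(P)\le |M|+1$.

\begin{theorem}\label{main}
Let $L$ be a link with a reduced pattern $P$. If every twist region has at least $12\,\kappa(P)$ crossings, then
$$\mu(L)=\beta(L)=\kappa(P).$$
In particular, $L$ satisfies the meridional rank conjecture.
\end{theorem}

For the patterns of twisted links, comparison with~\cite{BBK} identifies $\kappa(P)$ with the number of regions complementary to the checkerboard surface. For those patterns two crossings per twist region suffice~\cite{BBK}, a range that Theorem~\ref{main} does not cover. One would therefore like to replace $12\,\kappa(P)$ by a universal constant. This is impossible.

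\begin{theorem}\label{sharp}
There is a constant $C$ with the following property. For every $m\geq1$ there are two links $L,L'$ with the same reduced pattern $P$, and with at least $m$ crossings in each twist region, such that
$$\beta(L)<\beta(L')\le\kappa(P)\le Cm.$$
\end{theorem}

Thus the hypothesis of Theorem~\ref{main} is optimal up to the value of the factor $12$. Moreover, no formula that depends only on the pattern can hold under a universal bound on the twisting. We do not decide whether the equality $\mu=\beta$ alone holds under such a bound, but we show that this question is equivalent to the whole conjecture.

\begin{theorem}\label{equivalent}
Fix $m$. If the meridional rank conjecture holds for all links with a reduced pattern and at least $m$ crossings in each twist region, then it holds for all links.
\end{theorem}

Theorem~\ref{main} follows from two matching bounds. In Section~\ref{lower} we express the link group as a Dehn filling of a group $\Pi$, and we extract a bending from any set of meridians that generates $\Pi$ in a suitable weak sense. In Section~\ref{upper} we convert bendings into bridge positions; this needs no hypothesis on the twisting. In Section~\ref{twisted} we show that a small meridional generating set of the link group gives a weak generating set of $\Pi$. Theorems~\ref{sharp} and~\ref{equivalent} are proved in Section~\ref{fixed}.

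\section{Lower bounds on meridional rank}\label{lower}

Fix a link $L$ with a reduced pattern $P=(\Gamma,M)$, and put $G=\pi_1(S^3\setminus L)$. For $v\in M$, denote the endpoints by $v_0,v_1$ and the two faces along $v$ by $l_v,r_v$. Let $b_v$ be the third face at $v_0$, and $a_v$ the third face at $v_1$. We often omit the subscript. The four strands at $v_0$ and $v_1$ are the \emph{legs} of $v$. For a leg $e$ at $v_0$, let $e^v$ be the leg at $v_1$ reached by following $L$ through the twist region.

Let $\Theta$ be the graph with two vertices $N,S$ and one edge from $N$ to $S$ for each face of $\Gamma$. We place $N$ above and $S$ below the diagram. In the Dehn presentation of $G$, a crossing surrounded by regions $b,l,a,r$ gives the square relation $bl^{-1}=ra^{-1}$. Here the names $l,r$ are assigned according to the sense of twisting. The squares of a twist region stack to a rectangle with ends $b_v,a_v$ and with long sides $rl^{-1}r\cdots$ and $l^{-1}rl^{-1}\cdots$ of length $m_v$. Attaching these rectangles to $\Theta$ gives a complex with fundamental group $G$.

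We now replace the long sides by new edges. Let $T_v$ be the quotient of the unit square tiling of $\mathbb R^2$ by the translations $(2,0)$ and $(m_v,-1)$. Glue this torus to $\Theta$ by identifying its horizontal circle with the loop $r_vl_v^{-1}$. It has two \emph{vertical} edges, oriented upwards, one starting at $N$ and one at $S$. Attach a further square $Q_v$ with bottom $b_v$, top $a_v$, and these two edges as its sides. Doing this for all $v$ yields a square complex $K$. The edges of $\Theta$ are called \emph{horizontal}. Put $\Pi=\pi_1(K,N)$, and let $s_v\in\pi_1T_v$ be the class of $(m_v,-1)$. Killing $s_v$ turns $Q_v$ back into the rectangle above, so
$$G=\Pi/\langle\!\langle s_v : v\in M\rangle\!\rangle .$$
This is a combinatorial version of the description of $L$ by surgery on a fully augmented link.

The links of $N$ and $S$ in $K$ are both isomorphic to the vertex--face incidence graph $\Lambda$ of $\Gamma$: the outgoing vertical edge of $T_v$ corresponds to $v_0$, and the incoming one to $v_1$. Since $P$ is reduced, two faces of $\Gamma$ are disjoint or meet in a single edge. Hence
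\begin{equation}\label{link}
\text{$\Lambda$ is a simple bipartite plane graph, and each of its $4$-cycles bounds a face.}
\end{equation}
The link of $T_v$ is the $4$-cycle $(l_v,v_0,r_v,v_1)$. It follows that $K$ is nonpositively curved and that $T_v$ is locally convex, so $\pi_1T_v$ injects into $\Pi$.

A \emph{meridian loop} is a loop $xy^{-1}$, where $x,y$ are the two faces along a strand. A \emph{meridian} of $\Pi$ is an element freely homotopic to such a loop. Call a subgroup of $\Pi$ \emph{saturated} if it contains every conjugate of every $\pi_1T_v$ that it meets nontrivially. A subset \emph{weakly generates} $\Pi$ if every saturated subgroup containing it contains $\pi_1(\Theta,N)$.

\begin{proposition}\label{weak}
If $\Pi$ is weakly generated by $k$ meridians, then $k\geq\kappa(P)$.
\end{proposition}

We first describe a way of producing bendings. A set $E$ of strands \emph{blocks} an edge of $\Gamma$ if every cycle through that edge contains a strand of $E$. A partition of the strands is \emph{closed} if each part $E$ satisfies two conditions:
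\begin{enumerate}
\item[(i)] $E$ contains every strand that it blocks;
\item[(ii)] if $E$ contains both legs at one end of some $v\in M$, then it contains all four legs of $v$.
\end{enumerate}
These are versions of the coloring moves of~\cite{BKP2} and~\cite{BKVV}, respectively. A partition \emph{respects} a pair of strands if both lie in one part.

\begin{lemma}\label{pairs}
Suppose there are $j$ pairs of strands such that every closed partition respecting all of them has only one part. Then $\kappa(P)\le j+1$.
\end{lemma}

\begin{proof}
Start with the finest partition respecting the pairs, and with the function $h\equiv1$ on the strands. We will merge parts, lower $h$, and mark some vertices. Let $u(Z)$ be the number of marked vertices at which a cycle $Z$ turns. We maintain the inequalities
\begin{equation}\label{invariant}
\sum_e h(e)\le j+\#\{\text{parts}\},\qquad u(Z)+\sum_{e\subset Z}h(e)\geq\#\{\text{parts meeting }Z\},
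\end{equation}
which hold at the start.

If a part $E$ blocks a strand $e\notin E$, merge $E$ with the part of $e$ and lower $h(e)$ by one. Every cycle through $e$ met both parts, so \eqref{invariant} persists.

If (ii) fails for $E$ at one end of $v$, mark the other end, and treat its legs $e_1,e_2$ in turn: if $e_i$ is not yet in the part containing $E$, merge the two parts and lower $h(e_i)$ by one. A cycle through $v$ and $e_i$ meets $E$, so it meets fewer parts if $h(e_i)$ was lowered. For a cycle through $e_1$ and $e_2$, the number $u(Z)$ grows by one. If both values were lowered, then $e_1,e_2$ were in different parts, and this cycle too meets fewer parts. Again \eqref{invariant} persists.

The process ends with a closed partition, hence with a single part. Mark further vertices so that each $v\in M$ has exactly one marked end. Put
$$w(e)=2h(e)-1+\#\{\text{marked ends of } e\}.$$
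In other words, each end of $e$ adds $\frac12$ to $2h(e)$ if it is marked, and $-\frac12$ otherwise. Therefore $\sum w=2\sum h\le2(j+1)$, and
$$t(Z)+\sum_{e\subset Z}w(e)=2\Big(u(Z)+\sum_{e\subset Z}h(e)\Big)\geq2.$$
So $w$ is a bending.
\end{proof}

Taking the two legs at $v_0$ as a pair for each $v$, we obtain $\kappa(P)\le|M|+1$.

\begin{proof}[Proof of Proposition~\ref{weak}]
We build a saturated subgroup containing the given meridians, and record at most $k-1$ pairs of strands along the way.

\emph{Step 1: a labeled tree.} Map $K$ to the rose with petals indexed by $M$, by collapsing $\Theta$ and sending the vertical edges of $T_v$ to the petal $v$. The $i$-th meridian consists of a path from $N$, a meridian loop of a strand $e_i$, and the reverse path. Project these paths to the rose and lift them to its universal cover from a base node. They span a finite tree whose oriented edges are labeled by $M$. Let $n_i$ be the end of the $i$-th path. Give each node $n$ the label $E_n=\{e_i:n_i=n\}$.

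Apply the following moves for as long as they change anything. When nodes are identified, their labels are united.
\begin{enumerate}
\item Add to $E_n$ a strand that it blocks.
\item If $E_n$ contains both legs at one end of $v$, add the other two legs.
\item If $n\to n'$ is a $v$-edge and one of the statements $e\in E_n$, $e^v\in E_{n'}$ holds, enlarge a label so that both hold.
\item Identify two $v$-edges with the same origin, or with the same terminus.
\item Contract a $v$-edge if the label at one of its ends blocks $v$.
\end{enumerate}
Each move enlarges a label or shrinks the tree, so the process stops.

Call a $v$-edge $n\to n'$ \emph{active} if $e\in E_n$ and $e^v\in E_{n'}$ for some leg $e$. The nodes with nonempty labels and the active edges form a forest, whose components we call \emph{clusters}. There are at most $k$ clusters at the start, and their number never increases. Each of the moves (3)--(5) adds strands to one node on account of another. Whenever these two nodes lie in different clusters, record a pair consisting of an old strand of the first label and one of the incoming strands. Such a move joins two clusters, so at most $k-1$ pairs are recorded.

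Fix a closed partition respecting all recorded pairs. We claim that at every stage each label lies in a single part. Only the moves (3)--(5) on two nodes of the same cluster need checking. The tree path between these nodes is then active. In (3), the edge is already active by means of the other leg. So both legs at one end of $v$ lie in one part, and hence all four do. In (4), the two edges are active by means of the same leg, in which case the two labels intersect, or by means of different legs, in which case all four legs lie in one part. In (5), one label blocks $v$ and contains a leg. It thus blocks the other leg at that end, and again all four legs lie in one part. This proves the claim.

By Lemma~\ref{pairs}, it remains to show that the final label of the base node contains every strand.

\emph{Step 2: a covering.} Attach a $v$-loop to a node $n$ of the final tree whenever $E_n$ blocks $v$. Then attach infinite trees to obtain a covering $B$ of the rose. Label the new nodes by applying move (3), working outwards. A label that does not block $v$ contains at most one leg at each end of $v$. So each new label has at most one element, and it blocks no other edge because $\Gamma$ is $3$-edge-connected. A label that blocks $v$ contains all or none of its legs. Consequently:
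\begin{enumerate}
\item[(a)] each $E_n$ contains all the strands that it blocks;
\item[(b)] for each $v$-edge $n\to n'$, including loops, $e\in E_n$ if and only if $e^v\in E_{n'}$;
\item[(c)] $B$ is a tree with loops attached, and $n$ carries a $v$-loop if and only if $E_n$ blocks $v$.
\end{enumerate}

\emph{Step 3: cocycles.} Consider a family of functions $f_n$ from the faces of $\Gamma$ to $\mathbb Q$, one for each node of $B$. Call it \emph{compatible} if $f_n$ has equal values on the two sides of each strand in $E_n$, and if for each $v$-edge $n\to n'$ we have
\begin{equation}\label{compatible}
\begin{gathered}
f_{n'}(l)=f_n(l),\qquad f_{n'}(r)=f_n(r),\\
f_{n'}(a)=\begin{cases}f_n(b)& m_v\text{ even},\\ f_n(l)+f_n(r)-f_n(b)& m_v\text{ odd}.\end{cases}
\end{gathered}
\end{equation}
We claim that, given a node $n$ and an edge of $\Gamma$, there is a compatible family for which $f_n$ jumps across this edge if and only if $E_n$ does not block it.

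The jumps of $f_n$ form a flow on $\Gamma$, and each flow comes from a function that is unique up to a constant. A flow vanishing on $E_n$ is a combination of cycles avoiding $E_n$, so it vanishes on all blocked edges. This proves one implication.

For the other, delete from $\Gamma$ the edges blocked by $E_n$, and call the remaining components the \emph{islands} at $n$. Every edge of an island lies on a cycle of that island, and all valencies are at most three. Hence any values on the edges of an island at one vertex that obey the conservation law there extend to a flow on the island.

The equations~\eqref{compatible} match the solutions of the conservation law at $v_0$, for the node $n$, with those at $v_1$, for the node $n'$. Up to sign, the values on $v$ agree, and so do those on $e$ and $e^v$. By (a)--(c), deleted edges are matched with deleted edges. Beyond this, the equations only prescribe the additive constants along the edges of $B$ that are not loops.

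For each $v$-edge $n\to n'$, join the island of $v_0$ at $n$ to the island of $v_1$ at $n'$. The resulting graph of islands is a forest. Indeed, by (c), a circuit could use only loops at a single node $n$. It would give a cycle of $\Gamma$ that avoids $E_n$ and contains a blocked edge. We can therefore prescribe any flow on one island and extend it along the forest to a compatible family. This proves the claim.

\emph{Step 4: a saturated subgroup.} Let $K_B\to K$ be the covering pulled back from $B$. It contains a copy $\Theta_n$ of $\Theta$ for each node. A compatible family defines a $1$-cochain on $K_B$ as follows. On $\Theta_n$ it is $f_n$. On a vertical $v$-edge starting in $\Theta_n$, it is the value of $f_n$ on the path $rl^{-1}r\cdots$ or $l^{-1}rl^{-1}\cdots$ of length $m_v$ with the same origin. The equations~\eqref{compatible} are exactly the cocycle conditions on the squares over $T_v$ and $Q_v$.

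Let $H\le\pi_1K_B\le\Pi$ be the common kernel of these cocycles. It contains the $k$ meridians. To see that $H$ is saturated, consider a component of the preimage of $T_v$. If it lies over a loop at $n$, it is a copy of $T_v$. All our cocycles vanish on $s_v$ by definition, and on $rl^{-1}$ because $E_n$ blocks $v$. So they vanish on its whole fundamental group. Otherwise the component lies over a line in $B$. Its fundamental group is then generated by the loop $rl^{-1}$ at a node whose label does not block $v$. By Step 3, one of our cocycles is injective on this group.

Thus $H$ is saturated, and so it contains $\pi_1\Theta$. At the base node $n$, the function $f_n$ is therefore constant in every compatible family. By Step 3 and (a), the label $E_n$ contains every strand.
\end{proof}

\section{Upper bounds on bridge number}\label{upper}

The result of this section applies to all patterns and all amounts of twisting.

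\begin{proposition}\label{bridge}
If $L$ has pattern $P$, then $\beta(L)\le\kappa(P)$.
\end{proposition}

The difficulty lies in the negative values of a bending. We deal with them using the following result. For a set $D$ of vertices, $\delta(D)$ denotes the set of edges with exactly one end in $D$.

\begin{theorem}[Seb\H{o}~\cite{Se}]\label{sebo}
Let $X$ be a finite connected bipartite graph whose edges have length $\pm1$, with no cycle of negative length. Fix a vertex $p$, and let $\lambda(s)$ be the least length of a simple path from $p$ to $s$. Then $\lambda$ differs by exactly one at the two ends of each edge. If $D$ is a component of the subgraph induced by $\{\lambda\le i\}$, then $\delta(D)$ contains no negative edge when $p\in D$, and exactly one when $p\notin D$.
\end{theorem}

We call $\lambda(s)$ the \emph{level} of $s$. A vertex $s$ is \emph{attached} if $s$ and $p$ lie in one component of $\{\lambda\le\lambda(s)\}$.

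\begin{lemma}\label{paths}
If $s$ is attached and $\lambda(s')\geq\lambda(s)$, then the length of every simple path from $s$ to $s'$ is at least $\lambda(s')-\lambda(s)$, and has the same parity as this number.
\end{lemma}

\begin{proof}
The parity is clear. The sets $\delta(D)$, for the components $D$ of $\{\lambda\le i\}$, partition the edges between levels $i$ and $i+1$. The edges of the path in $\delta(D)$ have total length at least $0$, unless $D$ contains exactly one of $s,s'$. In that case the total is at least $1$ if $p\in D$, and at least $-1$ otherwise. For $i<\lambda(s)$ there is no such $D$. For $\lambda(s)\le i<\lambda(s')$ the only one is the component of $p$. For $i\geq\lambda(s')$ there are none or two, and in the latter case one contains $p$. Now sum over $i$.
\end{proof}

For the induction we need to generalize patterns. A \emph{web} is a connected graph $W\subset S^2$ with a matching that covers all vertices except at most one, the \emph{root}. Each matching edge is the axis of a cylinder $D^2\times[0,1]$, called a \emph{box}. The box contains a tangle whose endpoints lie on the two end discs and are joined to the strands at the corresponding vertices. Let $c(W)$ be the total number of critical points of these tangles with respect to the coordinate in $[0,1]$. A web without a root defines a link. A web with a root defines a tangle in the ball complementary to a neighborhood of the root. Turns and bendings are defined as before.

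Twist regions are boxes without critical points, so Proposition~\ref{bridge} is a special case of the next lemma.

\begin{lemma}
Let $w$ be a bending of a web $W$. Then the link of $W$ has a position in $\mathbb R^3$, or the tangle of $W$ has a position in a lower half-space, with at most $c(W)+\sum w$ critical points.
\end{lemma}

\begin{proof}
We induct on the \emph{negativity} $\sum_e\max(0,-w(e))$.

Suppose first that $w\geq0$, and put $w(e)$ turning points on each strand $e$. We orient the resulting segments and the matching edges as follows. The direction reverses at each turning point. At each vertex the strands all point in or all point out, and the matching edge continues their direction. This is possible because the number of reversals on every cycle is even. Since that number is also positive, there is no directed cycle.

Hence some function on $W$ increases along all segments. If there is a root, we may take it to be the highest point, after reversing all directions if necessary. Draw $W$ in a horizontal plane and lift it vertically to the graph of this function. This is an ambient isotopy, and the boxes become thin tubes around monotone arcs. There are $c(W)+\sum w$ critical points.

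Now let $e$ be a strand with $w(e)<0$, and let $p,q$ be its ends. Give each strand the length $w+1$ and each matching edge the length $-1$. A cycle $Z$ then has length $t(Z)+\sum_Z w$. So $w$ is a bending exactly when all cycles have positive even length. In particular $p\neq q$. Also $W-e$ is connected, since every tangle has an even number of endpoints.

Subdivide each strand of $W-e$ into as few edges of length $\pm1$ as possible, using two edges for length $0$. Apply Theorem~\ref{sebo} to the resulting graph $X$ and the vertex $p$. Closing up a shortest path with $e$, we find
\begin{equation}\label{level}
\lambda(q)+w(e)+1\in\{2,4,\dots\},\qquad\text{so}\quad\lambda(q)\geq2.
\end{equation}
Let $U$ be the component of $\{\lambda\le0\}$ containing $p$, and let $V$ be the component of $X-U$ containing $q$. Then $X-V$ is connected. Each edge of $\delta(V)$ has length $+1$ and joins an attached vertex of level $0$ in $U$ to an attached vertex of level $1$ in $V$.

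We may assume that the root, if there is one, lies in $V$. To see this, define $U',V'$ in the same way with $p$ and $q$ exchanged. By Lemma~\ref{paths}, simple paths from $q$ to attached vertices of level $1$ have positive length. So $U'$ contains no such vertex, and $U'\subset V$. The connected graph $X-V$ contains $p$ and misses $U'$, so it lies in $V'$. Thus every vertex lies in $V$ or in $V'$, and we exchange $p$ and $q$ if necessary.

Since $V$ and $X-V$ are connected, some simple closed curve crosses exactly $e$ and the edges of $\delta(V)$. It meets no box. Form a web $W_1$ by replacing the side containing $V$ with a root. Form a web $W_2$ by replacing the other side with a box, having $e$ at one end and all other cut strands at the other end. This box is to contain the tangle of $W_1$.

A cut strand $e'\neq e$ consists of the cut edge, a part of length $x_1$ outside $V$, and a part of length $x_2$ inside $V$. Thus $w(e')=x_1+x_2$. Put $w_i(e')=x_i$, and put $w_1(e)=0$ and $w_2(e)=w(e)+1$. Keep all other values. Then
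$$\sum w_1+\sum w_2=\sum w+1.$$
By the choice of subdivision, the negativities of $w_1$ and $w_2$ add up to one less than that of $w$.

We check that $w_1,w_2$ are bendings. Apart from the cycles inherited from $W$, there are three kinds of cycles. The length of a cycle through the root of $W_1$ is $2$ plus the length of a simple path between two attached vertices of level $0$, one of which may be $p$. The length of a cycle turning at the new box of $W_2$ is $2$ plus the length of a simple path between attached vertices of level $1$. The length of a cycle running through the new box is $w(e)+2$ plus the length of a simple path from an attached vertex of level $1$ to $q$. All these lengths are positive and even, by Lemma~\ref{paths} and~\eqref{level}.

By induction, the tangle of $W_1$ has a position in a lower half-space with at most $c(W_1)+\sum w_1$ critical points. We save one of them by the device familiar from connected sums. Follow the tangle down from its endpoint on $e$ to the first minimum. Pull this minimum along a descending arc until it is the lowest point. Regard the levels as concentric spheres centered there, and make the arc from $e$ to the center a radius by a level-preserving homeomorphism.

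Removing a thin neighborhood of this radius does not change the tangle up to homeomorphism. What remains is a cylinder foliated by level discs, with $e$ alone at one end and with one critical point fewer. After adding a braid to match the boundary identification, we use this cylinder as the new box. Then
$$c(W_2)+\sum w_2\le c(W)+\sum w_1-1+\sum w_2=c(W)+\sum w,$$
and the induction hypothesis for $W_2$ completes the proof.
\end{proof}

\section{Meridional rank conjecture for highly twisted links}\label{twisted}

We return to the notation of Section~\ref{lower}. The following proposition connects the link group $G$ with $\Pi$. Its proof occupies the rest of this section.

\begin{proposition}\label{filling}
If $G$ is generated by $k$ meridians and $m_v>12k$ for all $v\in M$, then $\Pi$ is weakly generated by $k$ meridians.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{bridge} gives $\mu(L)\le\beta(L)\le\kappa(P)$. If $\mu(L)<\kappa(P)$, then $m_v>12\mu(L)$ for all $v$. Propositions~\ref{filling} and~\ref{weak} then give $\mu(L)\geq\kappa(P)$, a contradiction.
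\end{proof}

\subsection{Proof of Proposition~\ref{filling}}

The proof uses Stallings folds~\cite{St}, a curvature count in the spirit of Wise~\cite{Wi}, and the idea of Arzhantseva and Ol'shanskii~\cite{AO} of exchanging part of a long relator for its short complement.

\begin{definition}
A \emph{carrier} is a finite connected square complex $Y$ with a combinatorial map to $K$, such that $\pi_1Y\to G$ is onto and there are subgroups $H_0\le\dots\le H_s=\pi_1Y$ of the following form.
\begin{enumerate}
\item $H_0$ is generated by $k$ elements, each freely homotopic to a closed lift of a meridian loop.
\item $H_{i+1}=\langle H_i,A_i\rangle$, where $A_i$ is conjugate to the fundamental group of a lift $T_v\to Y$ of one of the tori, and $A_i\cap H_i\neq1$.
\end{enumerate}
A \emph{wall} of $Y$ is a class of horizontal edges under the equivalence relation generated by being opposite in a square. A carrier is \emph{minimal} if it has the least possible number of walls.
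\end{definition}

Carriers exist: join $k$ meridian loops to a base point by paths, so as to represent the given generators. We modify carriers by three \emph{operations}.
\begin{enumerate}
\item[(O1)] Identify two oriented edges with the same image and the same origin, or two squares with the same image and the same boundary.
\item[(O2)] Attach a square along a path of two edges that maps to a corner of a square of $K$.
\item[(O3)] Let $C$ be a component of the preimage of $T_v$ that has edges over both $l_v$ and $r_v$, and has nontrivial image in $\pi_1T_v$. Replace $Y$ by the adjunction space $Y\cup_CT_v$.
\end{enumerate}
The first two are surjective on fundamental groups, and the third adds one step to the chain of subgroups. None increases the number of walls. So they all take minimal carriers to minimal carriers. Repeating (O1) makes $Y$ \emph{folded}, which means that its vertex links embed in $\Lambda$.

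\begin{lemma}\label{euler}
Every carrier satisfies $\chi(Y)\geq1-k$.
\end{lemma}

\begin{proof}
We follow the method of Peterson and Thom~\cite{PT}. Let $\mathcal U\supset\mathbb C\Pi$ be the algebra of operators affiliated to the von Neumann algebra of $\Pi$. Its modules have a nonnegative dimension, additive on short exact sequences, with $\dim\mathcal U=1$; see~\cite[Chapter 8]{Lu}. If $g\in\Pi$ has infinite order, then $g-1$ is injective on $\ell^2\Pi$, and hence invertible in $\mathcal U$.

A presentation of $\pi_1Y$ with $d$ generators and $d-1+\chi(Y)$ relations exhibits the module of cocycles $Z^1(\pi_1Y;\mathcal U)$ as the kernel of a map $\mathcal U^d\to\mathcal U^{d-1+\chi(Y)}$. Its dimension is therefore at least $1-\chi(Y)$. Suppose that a cocycle $z$ vanishes on $H_i$, and let $1\neq g\in A_i\cap H_i$. For $g'\in A_i$, the identity $z(gg')=z(g'g)$ gives $(g-1)z(g')=0$. So $z$ vanishes on $H_{i+1}$. Hence a cocycle is determined by its values on the generators of $H_0$, and the dimension is at most $k$.
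\end{proof}

\begin{lemma}\label{wide}
Let $Y$ be a folded minimal carrier, and let $C$ be a component of the preimage of $T_v$. If $C$ contains a reduced horizontal path of length $m_v-3$, then $C$ has nontrivial image in $\pi_1T_v$.
\end{lemma}

\begin{proof}
Cut $Y$ through the midpoints of its horizontal edges, and along the segments joining these midpoints across squares. The resulting \emph{pieces} consist of vertices, vertical edges, half-edges and half-squares. Each wall leaves one or two boundary graphs on the pieces, which we call \emph{sides}. A wall with a contractible side is a tree and has two sides, since a connected double cover of a finite graph is never a tree.

\emph{Pruning.} Suppose the link of a vertex is a single vertical direction or a single edge. Delete this vertex from its piece, together with its vertical edge and, if present, its half-edge and half-square. Repeat for as long as possible. This pruning serves only to analyze $Y$. It preserves the homotopy types of all pieces and sides. A vertex with two horizontal directions is never deleted, and it keeps these directions. This applies to all vertices on lifts of meridian loops and tori.

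To a vertex whose link has $\nu$ vertices and $\epsilon$ edges, assign the curvature $1-\nu/2+\epsilon/4$. The curvatures add up to $\chi(Y)$. Pruning preserves this sum, because the curvature of the deleted vertex passes to its neighbor.

After pruning, no link is empty, as every piece has a side. Nor is any link a single horizontal direction. Otherwise the original piece would be contractible, with a single contractible side. Deleting this piece and its wall from $Y$ would preserve the homotopy type, the meridian loops and the tori, contrary to minimality.

So every link after pruning either consists of two isolated vertices or has $\nu\geq3$. In the second case $\epsilon\le2\nu-4$, because the link is a simple bipartite plane graph. Hence all curvatures are nonpositive. When $\epsilon=2\nu-4$, the link is connected and all its faces have length four. By~\eqref{link}, a link of curvature zero is therefore one of the following: two isolated vertices, a path with three vertices, a $4$-cycle, or all of $\Lambda$.

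\emph{Columns.} Suppose the lemma fails, so that $C\to T_v$ lifts to $\mathbb R^2$. Write $m=m_v$, and let $y_0,\dots,y_{m-3}$ be the vertices of the given path, in the positive direction. For $1\le i\le m-4$, the \emph{column} of $y_i$ is the maximal vertical path in $C$ through $y_i$ all of whose edges lie in two squares over $T_v$. By the lift to $\mathbb R^2$, the columns are pairwise disjoint finite arcs or points. All their vertices have both directions $l$ and $r$, so they survive pruning together with the adjacent half-squares over $T_v$.

Call $i$ \emph{good} if all vertices of its column have curvature zero after pruning. Negative curvatures are at most $-\frac14$. By Lemma~\ref{euler}, at most $4k-4$ indices are not good.

No vertex of a good column has link $\Lambda$. Indeed, the column would continue in both directions from such a vertex. Its neighbors there would have three horizontal directions, and so would again have link $\Lambda$. The column would have no end.

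The only common neighbors of $l$ and $r$ in $\Lambda$ are $v_0$ and $v_1$. So each link along a good column is $\{l,r\}$, a path $(l,v_j,r)$, or the cycle $(l,v_0,r,v_1)$. The pruned piece is thus the product of the column with an interval. It follows that the original piece $X_i$ containing $y_i$ is contractible and has exactly two sides, both contractible. Its only vertices with two horizontal directions are those of the column. In particular, $X_i$ contains no $y_j$ with $1\le j\le m-4$ and $j\neq i$. It meets no lifted meridian loop, since $l$ and $r$ share no strand. It meets no lifted torus, since that torus would lie in $C$.

\emph{The exchange.} Discard the indices that are not good. Also discard the at most two good indices for which $X_i$ contains $y_0$ or $y_{m-3}$. We have discarded at most $4k-2$ indices, while $m-4\geq3(4k-1)$. So three consecutive indices $i,i+1,i+2$ remain.

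The edges of the path $y_{i-1},\dots,y_{i+3}$ belong to four distinct walls, all of which are trees. Let $Y_0$ be obtained from $Y$ by deleting $X_i,X_{i+1},X_{i+2}$ and the open edges and squares of these four walls. Then $Y$ deformation retracts to the union of $Y_0$ and this path of four edges. The rest of the path $y_0,\dots,y_{m-3}$ lies in $Y_0$.

Form $Y'$ by attaching to $Y_0$ a new arc from $y_{m-3}$ to $y_0$, which maps to three further horizontal steps in $T_v$ followed by one step down. The original path and this arc together represent $s_v$, which is trivial in $G$. Sliding the ends of the arc along the two remaining parts of the path gives a homotopy equivalence $Y'\simeq Y$ relative to $Y_0$, compatible with the maps to $G$. All lifted meridian loops and tori of $Y$ lie in $Y_0$, so $Y'$ is a carrier. We removed four walls and added three, which contradicts minimality.
\end{proof}

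To apply Lemma~\ref{wide} we need a form of Greendlinger's lemma. Let $\bar K$ be obtained from $K$ by attaching a disc along every cyclically reduced closed edge path in every $T_v$ that represents a nonzero multiple of $s_v$. Then $\pi_1\bar K=G$. The faces of a van Kampen diagram over $\bar K$ are squares and \emph{large} faces. A face is \emph{of type $v$} if it is a square of $T_v$ or a large face attached to $T_v$.

Call a diagram \emph{tight} if no two squares cancel along an edge, and no edge has a large face on one side and a face of the same type, possibly the same face, on the other. Suppose that one boundary edge of the diagram is marked. A corner is \emph{free} if its vertex is a boundary vertex of valency two that does not lie on the marked edge.

\begin{lemma}\label{green}
Let $\Delta$ be a tight diagram that does not consist of the marked edge alone. Then $\Delta$ has one of the following:
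\begin{enumerate}
\item a vertex of valency one not on the marked edge;
\item a square with a free corner;
\item a large face whose boundary is the union of a path of length at most three and a path all of whose interior corners are free.
\end{enumerate}
Moreover, every closed edge path that is null-homotopic in $\bar K$ bounds a tight diagram.
\end{lemma}

\begin{proof}
We assign angles. At an interior vertex, a corner between a horizontal and a vertical edge gets $\pi/2$. Any other corner there gets $2\pi/3$; it belongs to a large face and corresponds to a diagonal of the link of $T_v$. At a boundary vertex, a free corner gets $\pi$. The other corners get $\pi/2$ if the link of the vertex is connected, and $0$ if it is not. By the combinatorial Gauss--Bonnet theorem~\cite{MW}, the curvatures
$$2\pi-\pi\chi(\text{link})-\sum\text{angles}\qquad\text{and}\qquad 2\pi-\sum(\pi-\text{angle})$$
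of the vertices and of the faces, respectively, add up to $2\pi$.

The corners at an interior vertex form a closed walk made of diagonals and an even number of edges of $\Lambda$. The angle sum can be less than $2\pi$ only if the walk consists of two edges, of two diagonals, or of a diagonal and two edges. In the first two cases it backtracks. In the third it stays in the link of a single $T_v$, by~\eqref{link}. Tightness excludes all three, so interior vertices have nonpositive curvature.

Assume that (1) fails. Then the boundary vertices off the marked edge also have nonpositive curvature. The ends of the marked edge contribute less than $2\pi$, since they do not both have valency one. Hence some face has positive curvature. If it is a square, it has a free corner.

Suppose it is large. It has more than six corners, and each corner that is not free has exterior angle at least $\pi/3$. So it has a free corner. Not all its corners are free, as otherwise it would be all of $\Delta$ and would contain the marked edge. Each maximal run of free corners is flanked by corners of exterior angle at least $\pi/2$. A corner that flanks runs on both sides lies between two unmarked boundary edges. As it is not free, its vertex has disconnected link, and its exterior angle is $\pi$. Thus each run accounts for at least $\pi$. There is therefore just one run, and at most two corners are neither free nor flanking. This gives (3).

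For the last assertion, choose a diagram with the fewest large faces and, subject to that, the fewest squares. No two squares cancel. Suppose a large face shares an edge with a different face of the same type $v$. Their union is bounded by a path in $T_v$ representing a multiple of $s_v$. If the multiple is nonzero, we could replace the two faces by one large face. If it is zero, both faces are large and we could replace them by squares. Both contradict our choice.

Finally, suppose a large face of type $v$ lies on both sides of an edge. It encloses a subdiagram $\Delta'$ bounded by a nonempty reduced closed path in $T_v$. Choosing an innermost instance makes $\Delta'$ tight. Mark an edge at the base point of this path. Since the path is reduced, the first part of the lemma provides a free corner in $\Delta'$. Its two directions lie in the link of $T_v$. By~\eqref{link}, its face has type $v$. This face shares an edge with the enclosing face, which we have just excluded.
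\end{proof}

\begin{lemma}\label{lift}
Let $\gamma$ be an edge path in a minimal carrier $Y$. Suppose its image is homotopic in $\bar K$, relative to its ends, to a horizontal edge $x$. Then, after finitely many operations, the ends of $\gamma$ are joined by a lift of $x$.
\end{lemma}

\begin{proof}
Take a tight diagram for $\gamma x^{-1}$ and mark the edge $x$. We induct on the number of its edges; subdiagrams of tight diagrams are tight. If the diagram is a single edge, then $\gamma$ is the required lift. Otherwise we apply Lemma~\ref{green}. In case (1), we fold and delete a backtrack from $\gamma$. In case (2), we use (O2) to push $\gamma$ across the square.

In case (3), $\gamma$ has a subpath $\gamma'$ over some $T_v$ whose horizontal displacement is at least $m_v-3$ in absolute value. Using (O2), we can move the horizontal steps of $\gamma'$ past its vertical steps. After folding, the component $C$ over $T_v$ that contains $\gamma'$ therefore contains a reduced horizontal path of length $m_v-3$. By Lemma~\ref{wide}, we may apply (O3) to $C$. Now $\gamma'$ lies in a lift of $T_v$. So the rest of the boundary of the large face lifts to a path with the same ends as $\gamma'$, and we substitute this path for $\gamma'$.

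In each case the new path has the same ends as $\gamma$ and a smaller diagram.
\end{proof}

We can now prove Proposition~\ref{filling}. In a minimal carrier, choose a vertex over $N$ and a vertex over $S$. Since $\pi_1Y\to G$ is onto, each edge of $\Theta$ is homotopic in $\bar K$ to the image of a path between these two vertices. Repeated use of Lemma~\ref{lift} gives a carrier to which all of $\Theta$ lifts. Base this carrier at the lift of $N$, and consider the images in $\Pi$ of the $k$ generators of $H_0$. They are meridians. A saturated subgroup containing them contains the image of each $H_i$, by induction on $i$, and hence contains $\pi_1\Theta$. \qed

\section{Links with a fixed amount of twisting}\label{fixed}

Theorems~\ref{sharp} and~\ref{equivalent} rest on the same construction. In both we may assume that $m$ is positive and even. Take a pattern for a link $J$, and an arc $\alpha$ that crosses a face and joins two distinct strands. Replace $\alpha$ by a ladder with $d\geq2$ rungs, the first and last of which are subarcs of these two strands. Add the rungs to the matching, with $m$ crossings each. The resulting link $J_d$ is the union of $J$ and a chain of $d-1$ unknots. Every component has a maximum, so
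\begin{equation}\label{chain}
\beta(J_d)\geq\beta(J)+d-1.
\end{equation}
The point is that a long chain can follow a complicated arc without any additional maxima.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $J$ be the closure of the $2$-braid $\sigma^{m+1}\sigma^{-m}$, which is an unknot. Its pattern consists of two matching edges joined by two bigons. Let $\alpha$ join the two bigons through the outer face. The pattern $P$ of $L=J_d$ is the prism over a $(d+2)$-gon. It is reduced, and $\kappa(P)\le|M|+1=d+3$. Changing the exponent $m+1$ to $m+2$ gives a link $L'$ with the same pattern and with $d+1$ components. Thus $d+1\le\beta(L')\le\kappa(P)$. It remains to find $d$, bounded linearly in $m$, with $\beta(L)\le d$.

The two circles surrounding the twist regions of $J$ cobound an annulus that misses $J$ and meets $\alpha$ once. Inserting $m/2$ opposite full twists at these circles amounts to twisting $m/2$ times along the annulus; compare~\cite{BGL}. Hence $J\cup\alpha$ is obtained from the fixed spatial graph with $m=0$ by making $\alpha$ wind $m/2$ times parallel to a fixed circle.

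Put this fixed configuration in a position where $J$ has one maximum and one minimum, and where $\alpha$ leaves upwards from the maximum and downwards from the minimum. After the winding, $\alpha$ has at most $C'm$ critical points, with $C'$ independent of $m$. Let $d\geq2$ be their number.

Band surgery along $\alpha$ removes both critical points of $J$ and doubles those of $\alpha$. The link $L$ is obtained from the result by replacing $d$ short sections of the band with rational tangles, one for each rung. Slide these tangles along the band so that one lies at each critical point of $\alpha$. A rational tangle can be positioned with all four ends pointing down and with two maxima as its only critical points, or likewise upside down. So $L$ has a position with $2d$ critical points, and $\beta(L)\le d$.
\end{proof}

\begin{lemma}\label{conjugates}
For any $J$ and $\alpha$, there is a $d$ with $\mu(J_d)\le\mu(J)+d-1$.
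\end{lemma}

\begin{proof}
The arc $\alpha$ divides its face into two regions $r,r'$. Consider the Dehn presentation of $J_d$, normalized by $r=1$. The regions and crossings outside the ladder define a finitely presented group $G'$, which does not depend on $d$. It maps to the group of $J_d$, and its quotient by the normal closure of $r'$ is the group of $J$. Therefore $G'$ is generated by $\mu(J)$ meridians together with finitely many conjugates $g_jr'g_j^{-1}$, where $1\le j\le q$ and we may assume $q\geq1$.

Put $d=2q+1$. The squares of the ladder give generators $x_1,\dots,x_{2q}$. These are meridians, because the squares are adjacent to $r$. The relations in the rung between $x_{2j-1}$ and $x_{2j}$ show that $r'\in\langle x_{2j-1},x_{2j}\rangle$. Consider the subgroup generated by the $\mu(J)$ meridians above and the $2q$ meridians
$$g_jx_{2j-1}g_j^{-1},\qquad g_jx_{2j}g_j^{-1}.$$
It contains each $g_jr'g_j^{-1}$, hence the image of $G'$, hence each $g_j$, and hence each $x_i$. So it is the whole group of $J_d$.
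\end{proof}

\begin{proof}[Proof of Theorem~\ref{equivalent}]
Suppose that $\mu(J)<\beta(J)$. If we allow twist regions without crossings, then $J$ has a reduced pattern. Indeed, write $J$ as the closure of an $n$-braid with $n\geq3$, and write this braid as a product of at least three factors $\sigma_1^{i_1}\cdots\sigma_{n-1}^{i_{n-1}}$ with integer exponents. The resulting pattern, a brick wall on a cylinder, is reduced.

Let $v$ be a twist region with fewer than $m$ crossings. Split it into two twist regions of opposite sense, each with at least $m$ crossings, joined by a bigon. This does not change $J$. Let $\alpha$ run from a strand of this bigon, across the adjacent old face, to an old strand. Choose $d$ as in Lemma~\ref{conjugates}. By~\eqref{chain}, we have $\mu(J_d)<\beta(J_d)$.

The graph of $J_d$ arises from the original graph by repeatedly joining the midpoints of two distinct edges of a face. This preserves $3$-connectivity, so the new pattern is reduced. It has one fewer twist region with fewer than $m$ crossings. Repeating the construction yields a counterexample with a reduced pattern and at least $m$ crossings in every twist region.
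\end{proof}

\end{document}
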